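\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathscr A}
\newcommand{\cB}{\mathscr B}
\newcommand{\cC}{\mathscr C}
\newcommand{\cE}{\mathscr E}
\newcommand{\cF}{\mathscr F}
\newcommand{\cJ}{\mathscr J}
\newcommand{\cO}{\mathscr O}
\newcommand{\cP}{\mathscr P}
\newcommand{\cQ}{\mathscr Q}
\newcommand{\cS}{\mathscr S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\wt}{wt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
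\newtheorem{convention}[thm]{Convention}
\newtheorem{alg}[thm]{Algorithm}
\numberwithin{equation}{section}

\title[Fano varieties are rationally connected]{Fano varieties in positive characteristic\\ are rationally connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}: {\small We prove that any finite number of general points of a smooth Fano variety in positive characteristic lie on a single irreducible rational curve. The same holds for a klt pair with nef and big anti-log-canonical divisor, provided that it has a log resolution. The main step is \ref{thm:model}, which finds a purely inseparable cover with positive tangent sheaf. The curves are then constructed from jets in \ref{prop:curves}.}

\section{Introduction}

Two points of a smooth Fano variety can be joined by a chain of rational curves, in any characteristic, by the theorem of Campana \cite{Ca} and Koll\'ar--Miyaoka--Mori \cite{KMM}. In characteristic zero a chain through general points can be smoothed, so the variety is rationally connected. The smoothing needs free rational curves, and in characteristic $p$ there may be none: Waldron and Witaszek \cite{WW} have found a smooth Fano fourfold without any. Whether smooth Fano varieties in characteristic $p$ are nevertheless rationally connected has been open since \cite{Ca,KMM}; see the introduction of \cite{JLR} for the present state of the problem. We show that they are.

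\begin{thm}\label{thm:main}
Let $(X,\Delta)$ be a projective klt pair over an algebraically closed field of characteristic $p>0$. Suppose that it admits a log resolution and that $-(K_X+\Delta)$ is nef and big. Then for every $m\geq1$ there are a variety $T$ and a morphism $f:T\times\PP^1\to X$ such that
$$T\times(\PP^1)^m\to X^m,\qquad (\tau,z_1,\dots,z_m)\mapsto\big(f(\tau,z_1),\dots,f(\tau,z_m)\big)$$
is dominant. In particular, every smooth Fano variety is rationally connected, in every dimension and every characteristic.
\end{thm}

In characteristic zero the statement for klt pairs is due to Zhang \cite{Zh}, see also \cite{HM}. In characteristic $p$, general Fano complete intersections are separably rationally connected \cite{CZ}, but by \cite{WW} the word ``separably'' cannot be added to \ref{thm:main}. Chain connectedness is known for log Fano threefolds when $p>5$ \cite{GNT}, and was recently proved for all globally $F$-regular varieties by Jovinelly, Lehmann and Riedl \cite{JLR}. Theorem \ref{thm:main} needs no Frobenius splitting and no bound on $p$, and it gives irreducible curves. Since log resolutions exist in dimension three \cite{CP}, it covers all klt log Fano threefolds.

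The tangent sheaf of $X$ may have negative quotients, so we first replace $X$ by a homeomorphic variety on which it has none.

\begin{thm}\label{thm:cover}
Let $(X,\Delta)$ be as in \ref{thm:main}, and fix an ample divisor on $X$. There is a finite purely inseparable morphism $Y\to X$, with $Y$ normal, such that every non-zero torsion-free quotient of every Frobenius pull-back of $T_Y$ has positive degree.
\end{thm}

The use of foliations and purely inseparable covers to improve the tangent sheaf appears in Shen \cite{Sh}, and \cite{JLR} obtains such a cover for globally $F$-regular varieties. There the splitting excludes negative quotients and forces the tower of covers to stop. We have no splitting, and argue as follows. If no cover works, then two algorithms produce an infinite tower of subfields of $k(X)$, \ref{prop:tower}, with a common non-constant function. This last point is a count in the manner of Bost \cite{Bo} and Bogomolov--McQuillan \cite{BM}. The slopes of direct images along the tower filter the section rings of $X$; compare the Harder--Narasimhan filtrations of \cite{XZ} in characteristic zero. A Wronskian shows that this filtration respects Jacobian determinants, \ref{prop:jacobian}, and a valuation extracted from it contradicts the klt condition. This argument takes the place of the weak positivity theorem in \cite{Zh}.

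The curves on $Y$ come from jets of its affine cone. The construction, in which a harmonic sum forces a jet to be the jet of a polynomial map, is that of Guo and Xie's proof of the Miyaoka--Mori theorem \cite{GX}, and the sum goes back to Demailly \cite{De}. What we add is a count of the Taylor coefficients that remain algebraically independent, \ref{claim:free}. It shows that the curves pass through any number of general points, so no chain ever has to be smoothed.

\section{Preliminaries}

\subsection{Set-up}

We work over an algebraically closed field $k$ of characteristic $p>0$, and $q$ always denotes a power of $p$. We fix a normal projective variety $X$ of dimension $n\geq1$, with function field $L$, and an ample divisor $H$ on it. The hypotheses of \ref{thm:main} are used only in \ref{thm:model}.

\begin{defn}
A \emph{model} is a subfield $F$ of the perfect closure of $L$ such that $L^q\subset F\subset L^{1/q}$ for some $q$. We write $X_F$ for the normalisation in $F$ of the Frobenius twist $(X,\cO_X^q)$, and $\Omega_F$ for its cotangent sheaf.
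\end{defn}

Each $X_F$ is a normal projective variety homeomorphic to $X$, and an inclusion $E\subset F$ gives a finite purely inseparable $k$-morphism $\pi:X_F\to X_E$. Pull-back identifies the Weil $\Q$-divisors on all the $X_F$ with those on $X$, and we put $\deg M=M\cdot H^{n-1}$. Degrees are thus unchanged by pull-back. The map $x\mapsto x^q$ identifies $X_F$ with $X_{F^q}$ as abstract schemes, carries $\Omega_F$ to $\Omega_{F^q}$, and multiplies degrees by $q$. We call this \emph{transport}.

\begin{convention}
Sheaves are coherent, and closed subsets of codimension at least two are ignored. So we may treat the $X_F$ as smooth, the maps $\pi$ as flat, and torsion-free sheaves as locally free. Degrees and slopes of a sheaf are those of its quotient by torsion. Pull-backs to larger models are often left implicit.
\end{convention}

\subsection{Slopes}

We use two theorems about torsion-free sheaves on a polarised normal projective variety. Some Frobenius pull-back of such a sheaf has strongly semistable Harder--Narasimhan quotients, and a tensor product of strongly semistable sheaves is strongly semistable. See \cite[Theorems 2.7 and 6.1]{La1} and \cite{RR}, and \cite[\S2.1]{La2} for normal varieties.

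A sheaf $\cE$ on $X_F$ therefore acquires, on a larger model, a \emph{strong filtration} whose quotients are strongly semistable with decreasing slopes. List these slopes with multiplicity as $\mu_1(\cE)\geq\dots\geq\mu_{\rk\cE}(\cE)$. Let $\mu^+(\cE)$ and $\mu^-(\cE)$ be the first and the last, with $\mu^\pm(0)=\mp\infty$, and put $S_j(\cE)=\mu_1(\cE)+\dots+\mu_j(\cE)$, with $S_0=0$. The following consequences are standard, and will be used without comment.

\begin{lem}\label{lem:slopes}
Let all sheaves be torsion-free.
\begin{enumerate}
\item[(i)] If $\cE\to\cF$ is injective then $\mu^+(\cE)\leq\mu^+(\cF)$. If it is generically surjective then $\mu^-(\cE)\leq\mu^-(\cF)$. If it is non-zero then $\mu^-(\cE)\leq\mu^+(\cF)$.
\item[(ii)] We have $\mu^\pm(\cE\otimes\cF)=\mu^\pm(\cE)+\mu^\pm(\cF)$ and $\mu^\pm(\cE^*)=-\mu^\mp(\cE)$. Pull-back by the absolute Frobenius $\Fr$ multiplies all slopes by $p$.
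\item[(iii)] If $0\to\cA\to\cE\to\cB\to0$ is exact, then $\mu^-(\cE)\geq\min(\mu^-(\cA),\mu^-(\cB))$, and
$$S_j(\cE)\leq\max_{a+b=j}\big(S_a(\cA)+S_b(\cB)\big),\qquad \deg\cA+S_b(\cB)\leq S_{b+\rk\cA}(\cE).$$
\end{enumerate}
\end{lem}

In (iii), each of the displayed inequalities is clear at the vertices of the polygon on its left, and follows elsewhere because the right-hand side is concave.

\begin{defn}
For a model $F$ we put
$$\nu_j(F)=\mu_j(\Omega_F),\qquad S_j(F)=S_j(\Omega_F),\qquad \Pi(F)=\max_{0\leq j\leq n}S_j(F).$$
So $\Pi(F)$ is the sum of the positive slopes of $\Omega_F$. For models $E\subset F$, the \emph{cost} $c(F/E)$ is the least $c\in[0,\infty]$ such that $\mu^-(\pi_*\cE)\geq\mu^-(\cE)-c$ for all torsion-free $\cE$ on $X_F$.
\end{defn}

Cost is subadditive in towers, and $c(F^q/E^q)=q\,c(F/E)$ by transport. Theorem \ref{thm:cover} says that $\nu_1(F)<0$ for some model $F\supset L$.

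\subsection{Foliations}

Let $F^p\subset G\subset F$. Let $\cC_G\subset\Omega_F$ be the saturated subsheaf spanned generically by $dG$, and put $\cQ_G=\Omega_F/\cC_G$. We recall the following from \cite{Ek}. The assignment $G\mapsto\cQ_G^*$ is a bijection onto the saturated subsheaves of the tangent sheaf that are closed under brackets and $p$th powers, and $G=\{x\in F: dx\in\cC_G\}$. In codimension one, $\cO_{X_F}$ locally has a $p$-basis of which a part is a $p$-basis of $\cO_{X_G}$ over $\cO_{X_F}^p$. Hence $\Omega_{X_F/X_G}=\cQ_G$, the sheaf $\Omega_{X_G/X_{F^p}}$ pulls back to $\cC_G$, and there is an exact sequence
\begin{equation}\label{eq:ekedahl}
0\to\Fr^*\cQ_G\to\pi^*\Omega_G\to\cC_G\to0.
\end{equation}

\begin{lem}\label{lem:push}
Let $G$ be as above, and let $\cE$ be torsion-free on $X_F$.
\begin{enumerate}
\item[(i)] The sheaf $\pi^*\pi_*\cE$ has a filtration with quotients $\cE\otimes T^j\cQ_G$, for $0\leq j\leq(p-1)\rk\cQ_G$. Here $T^0\cQ_G=\cO$, the ranks of the $T^j\cQ_G$ add up to $p^{\rk\cQ_G}$, and for $j\geq1$ the slopes of $T^j\cQ_G$ lie between $j\mu^-(\cQ_G)$ and $j\mu^+(\cQ_G)$.
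\item[(ii)] We have $c(G^{1/p}/F)\leq n\max(0,-\mu^-(\cC_G))$.
\end{enumerate}
\end{lem}

\begin{proof}
Filter by powers of the ideal of the diagonal in $X_F\times_{X_G}X_F$. In terms of a $p$-basis, the $j$th quotient $T^j\cQ_G$ is $\Sym^j\cQ_G$ modulo $p$th powers. It is a quotient of $\cQ_G^{\otimes j}$, and embeds in $\cQ_G^{\otimes j}$ by symmetrisation. This gives (i). For (ii), apply (i) to the extension $G^{1/p}/F$. By transport, the slopes of its relative cotangent sheaf are those of $\cC_G$ divided by $p$.
\end{proof}

The strong filtration of $\Omega_F$ need not be defined on $X_F$. When it is not, the failure itself yields a foliation. This device goes back to \cite{MR}, and is also used in \cite{JLR}.

\begin{lem}\label{lem:gap}
Write $\nu_i=\nu_i(F)$, and suppose that $\nu_j>\nu_{j+1}$ and $\nu_j>p\nu_{j+1}$ for some $1\leq j<n$. Let $\cP$ be the member of rank $j$ in the strong filtration of $\Omega_F$. Then there is a field $F^p\subset G\subset F$ such that either
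\begin{enumerate}
\item[(a)] $\cP$ is the pull-back of $\cC_G$, or
\item[(b)] $\cC_G\neq0$ and $\mu^-(\cC_G)\geq p(\nu_j-\nu_{j+1})$.
\end{enumerate}
\end{lem}

\begin{proof}
Order a basis $\omega_1,\dots,\omega_n$ of the generic stalk of $\Omega_F$ so that $\cP$ is generically spanned by the forms $\omega_a+\sum_{b>j}g_{ab}\omega_b$, for $a\leq j$. Let $q$ be minimal such that all $g_{ab}$ lie in $F^{1/q}$.

If $q=1$, then $\cP$ is defined on $X_F$. Its annihilator $\cF$ in the tangent sheaf has $\mu^-(\cF)=-\nu_{j+1}$, and the quotient $\cP^*$ has $\mu^+(\cP^*)=-\nu_j$. The hypotheses also give $\nu_j>2\nu_{j+1}$. So the map $\cF\otimes\cF\to\cP^*$ given by the bracket vanishes, and so does the map $\Fr^*\cF\to\cP^*$ given by the $p$th power. Hence (a) holds.

If $q>1$, the pull-back of $\Omega_F$ to $X_{F^{1/q}}$ has a canonical connection, for which the $\omega_a$ are horizontal. The second fundamental form of $\cP$ is a linear map
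$$\cP\otimes(\Omega_F/\cP)^*\to\Omega_{F^{1/q}}$$
whose image is generically spanned by the $dg_{ab}$. The source has $\mu^-=\nu_j-\nu_{j+1}$. Put $G=F^p(g_{ab}^q)$. Then $G\neq F^p$ by the minimality of $q$, and transport gives $\mu^-(\cC_G)\geq q(\nu_j-\nu_{j+1})$.
\end{proof}

\section{Improving the cotangent sheaf}

Throughout this section and \S\ref{ss:wronski} we suppose that
\begin{equation}\label{eq:hyp}
\nu_1(F)\geq0\quad\text{for every model }F.
\end{equation}

\subsection{Two algorithms}

The first algorithm shrinks the positive part of the cotangent sheaf at no cost.

\begin{alg}[Cover]\label{alg:cover}
Let $F$ be a model. If $\Pi(F)=0$, put $F^\sharp=F$. Otherwise let $j$ be the first index with $\nu_{j+1}<\nu_j/p$, and take $G$ from \ref{lem:gap}. If there is no such index, take $G=F$. Put $F^\sharp=G^{1/p}$.
\end{alg}

\begin{lem}\label{lem:cover}
We have $F\subset F^\sharp\subset F^{1/p}$ and $c(F^\sharp/F)=0$. With $\kappa=1/(2np^{n-1})$,
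$$S_i(F^\sharp)\leq\max_{l\geq i}S_l(F)-\kappa\,\Pi(F)\qquad(0\leq i\leq n).$$
In particular $\Pi(F^\sharp)\leq(1-\kappa)\Pi(F)$.
\end{lem}

\begin{proof}
We may suppose that $\Pi(F)>0$, so that $\nu_1>0$. In the algorithm $\nu_j\geq\nu_1/p^{n-1}$ and $p(\nu_j-\nu_{j+1})\geq\nu_j$. If there is no index $j$, then $\nu_n\geq\nu_1/p^{n-1}$. So in every case $\cC_G\neq0$ and
$$\mu^-(\cC_G)\geq\nu_1/p^{n-1}\geq2\kappa\,\Pi(F).$$
The cost is zero by \ref{lem:push}(ii). By \eqref{eq:ekedahl} and transport, there are $a,b$ with $a+b=i$ and $S_i(F^\sharp)\leq S_a(\cQ_G)+S_b(\cC_G)/p$. Now $S_b(\cC_G)\leq\deg\cC_G$, and $S_a(\cQ_G)\leq S_l(F)-\deg\cC_G$ for $l=a+\rk\cC_G\geq i$. Finally $(1-1/p)\deg\cC_G\geq\kappa\,\Pi(F)$.
\end{proof}

The second algorithm divides by the directions in which the cotangent sheaf is very negative. To say which these are, let $r\leq n$ be the largest integer for which there is a constant $R\geq1$ with
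\begin{equation}\label{eq:R}
\nu_r(F)\geq-R\,\Pi(F)\quad\text{for every model }F.
\end{equation}
By \eqref{eq:hyp} we have $r\geq1$. Fix such an $R$.

\begin{defn}
Put $\gamma(F)=-S_{r+1}(F)-nR\,\Pi(F)$ if $r<n$, and $\gamma(F)=+\infty$ if $r=n$. The model $F$ is \emph{wide} if $\gamma(F)>2R\,\Pi(F)$.
\end{defn}

Wide models exist. Indeed, if $r<n$, the maximality of $r$ gives a model with $\nu_{r+1}<-(1+(n+2)R)\Pi$, and $S_{r+1}\leq\Pi+\nu_{r+1}$. Wideness is preserved by transport, so there is a wide model contained in $L$.

Suppose that $F$ is wide and $r<n$. Since $S_r\geq-nR\,\Pi$ by \eqref{eq:R}, we have
\begin{equation}\label{eq:wide}
\nu_{r+1}\leq-\gamma<0,\qquad \nu_r\geq-R\,\Pi>-\gamma/2.
\end{equation}
So \ref{lem:gap} applies with $j=r$. Its case (b) is impossible, because $\nu_r-\nu_{r+1}>\gamma/2>\Pi\geq\nu_1$. We can therefore proceed as follows.

\begin{alg}[Quotient]\label{alg:quotient}
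For $F$ wide, let $F^\flat$ be the field between $F^p$ and $F$ for which $\cC_{F^\flat}$ is the member of rank $r$ in the strong filtration of $\Omega_F$. If $r=n$, this means $F^\flat=F$.
\end{alg}

\begin{lem}\label{lem:quotient}
Let $F$ be wide.
\begin{enumerate}
\item[(i)] We have $\mu^-(\cC_{F^\flat})\geq-R\,\Pi(F)$ and $\mu^+(\cQ_{F^\flat})\leq-\gamma(F)$.
\item[(ii)] We have $\Pi(F^\flat)\leq\Pi(F)$, $\gamma(F^\flat)\geq p\gamma(F)$ and $\gamma(F^\sharp)\geq\gamma(F)$. In particular $F^\flat$ and $F^\sharp$ are wide.
\item[(iii)] If $E\subset F$ is wide and $R\,\Pi(E)<\gamma(F)$, then $E^\flat\subset F^\flat$.
\end{enumerate}
\end{lem}

\begin{proof}
All is clear if $r=n$, so let $r<n$. Part (i) is \eqref{eq:wide}. By \eqref{eq:ekedahl}, the $S_j(F^\flat)$ are at most the partial sums of the decreasing sequence $\nu_1,\dots,\nu_r,p\nu_{r+1},\dots,p\nu_n$. Hence $\Pi(F^\flat)\leq\Pi(F)$, and
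$$S_{r+1}(F^\flat)\leq pS_{r+1}(F)-(p-1)S_r(F)\leq pS_{r+1}(F)+(p-1)nR\,\Pi(F).$$
This gives $\gamma(F^\flat)\geq p\gamma(F)$. Since $\nu_{r+1}<0$, \ref{lem:cover} gives $S_{r+1}(F^\sharp)\leq S_{r+1}(F)$, which completes (ii). In (iii), the natural map $\cC_{E^\flat}\to\cQ_{F^\flat}$ vanishes by (i). So $dx\in\cC_{F^\flat}$ for all $x\in E^\flat$.
\end{proof}

\subsection{A tower of fields}

Fix a wide model $F_0\subset L$, and put $F_{i+1}=F_i^\flat$. Write $\Pi_0=\Pi(F_0)$ and $\gamma_0=\gamma(F_0)$. By \ref{lem:quotient}, $\Pi(F_i)\leq\Pi_0$ and $\gamma(F_i)\geq p^i\gamma_0$.

\begin{prop}\label{prop:tower}
The tower $L\supset F_0\supset F_1\supset\cdots$ has the following properties.
\begin{enumerate}
\item[(a)] The intersection $\bigcap_iF_i$ contains a non-constant function.
\item[(b)] For every $\eps>0$ there is a power $q_0$ of $p$ with the following property. For all $i,e\geq0$, and $q=p^eq_0$, there is a model $E\subset F_i$ that contains both $F_i^q$ and $F_{i+e}^{q_0}$, and satisfies $c(E/F_i^q)\leq\eps q$.
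\end{enumerate}
\end{prop}

\begin{proof}
(a) If $r=n$ the tower is constant, so let $r<n$. Let $A$ be an ample divisor of degree $\eta$ on $X_{F_0}$, and put $V=H^0(X_{F_0},mA)\subset F_0$. Let $d_i$ be the dimension of the $F_i$-span of $V$. We bound $d_i$ independently of $i$.

Let $\pi_i:X_{F_0}\to X_{F_i}$ be the natural map. The subsheaf $\cS\subset\pi_i^*\pi_{i*}\cO(mA)$ generated by $V$ has rank $d_i$ and non-negative degree. Applying \ref{lem:push}(i) repeatedly, we filter $\pi_i^*\pi_{i*}\cO(mA)$ with quotients
$$\cO(mA)\otimes\bigotimes_{l<i}T^{j_l}\cQ_{F_{l+1}},$$
where $\cQ_{F_{l+1}}$ is taken on $X_{F_l}$. Such a quotient has $\mu^+\leq m\eta-\sum_lj_lp^l\gamma_0$.

Let $t\geq0$ be minimal with $p^t\gamma_0\geq2m\eta$. The quotients with $j_l=0$ for all $l\geq t$ have $\mu^+\leq m\eta$, and their total rank is at most $p^{(n-r)t}$. All the others have $\mu^+\leq-m\eta$. Since $\deg\cS\geq0$, at least half of the rank of $\cS$ comes from quotients of the first kind. Hence $d_i\leq2p^{(n-r)t}=O(m^{n-r})$, uniformly in $i$.

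As $r\geq1$, we can fix $m$ such that $d_i<\dim_kV$ for all $i$. The $d_i$ are non-decreasing, so they are constant for $i\geq i_0$. From a $k$-basis of $V$ choose a basis of the $F_{i_0}$-span of $V$. It is then a basis of the $F_i$-span for all $i\geq i_0$. The coefficients that express another member of the $k$-basis in terms of it lie in every $F_i$, and they do not all lie in $k$.

(b) Choose $N$ with $2nR(1-\kappa)^N\Pi_0\leq\eps$, and put $q_0=p^N$. Apply \ref{alg:cover} $N$ times to $F_i$. We obtain a wide model $E_0$ with
$$F_i\subset E_0\subset F_i^{1/q_0},\qquad c(E_0/F_i)=0,\qquad 2nR\,\Pi(E_0)\leq\eps,\qquad \gamma(E_0)\geq\gamma_0.$$
Put $E_{j+1}=E_j^\flat$. Since $R\,\Pi(F_{i+j})\leq R\,\Pi_0<\gamma_0\leq\gamma(E_j)$, induction and \ref{lem:quotient}(iii) give $F_{i+j}\subset E_j$ for all $j$.

By \ref{lem:push}(ii) and \ref{lem:quotient}, we have $c(E_{j+1}^{1/p}/E_j)\leq\eps/2$. In the tower
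$$F_i\subset E_0\subset E_1^{1/p}\subset\dots\subset E_e^{1/p^e}$$
the costs are therefore at most $0,\eps/2,\eps/(2p),\dots$, so their sum is at most $\eps$. Take $E=(E_e^{1/p^e})^q=E_e^{q_0}$. It contains $F_i^q$ with cost at most $\eps q$, it contains $F_{i+e}^{q_0}$, and it lies in $E_0^{q_0}\subset F_i$.
\end{proof}

\section{Jacobians and valuations}

\subsection{A filtration of the section rings}\label{ss:wronski}

Let $Z$ be a normal projective variety with function field $L$. By a \emph{section} we mean a pair $(M,s)$, where $M$ is a Weil divisor on $Z$ and $s\in H^0(Z,M)\subset L$. We usually write just $s$. Sections can be multiplied, and two sections of the same divisor can be added.

Fix a rational $n$-form $\theta\neq0$, and let $K_Z$ be its divisor. For sections $s_0,\dots,s_n$ of $M$, their Jacobian
$$\Jac(s_0,\dots,s_n)=s_0^{n+1}\,d(s_1/s_0)\wedge\dots\wedge d(s_n/s_0)\,/\,\theta$$
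is a section of $K_Z+(n+1)M$. Indeed, on the smooth locus it is the determinant of the $1$-jets of the $s_j$, and this also defines it when $s_0=0$.

\begin{defn}
A \emph{gauge} on $Z$ is a function $\varphi$ from sections to $[0,\infty]$ such that $\varphi(0,1)=0$, $\varphi(M,0)=\infty$, and
\begin{gather}
\varphi(s+t)\geq\min(\varphi(s),\varphi(t)),\quad \varphi(st)\geq\varphi(s)+\varphi(t),\quad\varphi(s^m)=m\varphi(s),\label{eq:gauge}\\
\varphi\big(\Jac(s_0,\dots,s_n)\big)\geq\varphi(s_0)+\dots+\varphi(s_n).\label{eq:jac}
\end{gather}
\end{defn}

We construct a gauge on $X$ from the tower. Let $E\subset L$ be a model and $\pi:X\to X_E$ the natural map. For a non-zero section $s$ of $M$ put
$$\lambda_E(s)=\sup\{\mu^-(\cE):\ \cE\subset\pi_*\cO_X(M),\ s\text{ lies in the generic stalk of }\cE\},$$
and put $\lambda_E(0)=\infty$. Then $0\leq\lambda_E(s)\leq\deg M$ for $s\neq0$. For the first inequality take the subsheaf generated by $s$, and for the second use the non-zero map $\pi^*\cE\to\cO_X(M)$. Taking sums and products of subsheaves shows that $\lambda_E$ satisfies the two inequalities in \eqref{eq:gauge}. For $E\subset E'\subset L$, pull-back, push-forward and transport give respectively
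\begin{equation}\label{eq:lambda}
\lambda_{E'}\geq\lambda_E,\qquad\lambda_E\geq\lambda_{E'}-c(E'/E),\qquad\lambda_{E^q}(s^q)\geq q\lambda_E(s).
\end{equation}
Define
$$\chi(s)=\inf_i\lambda_{F_i}(s),\qquad\psi(s)=\sup_m\frac{\chi(s^m)}m=\lim_{m\to\infty}\frac{\chi(s^m)}m.$$

\begin{prop}\label{prop:jacobian}
The function $\psi$ is a gauge on $X$, and is finite on non-zero sections. There is an effective divisor $M_0$ with $\psi(M_0,1)>0$.
\end{prop}

\begin{proof}
We have $0\leq\psi(s)\leq\deg M$ for $s\neq0$, and \eqref{eq:gauge} follows from the properties of $\lambda_E$; for sums, use $(s+t)^q=s^q+t^q$.

Let $f\in\bigcap F_i$ be non-constant, and let $M_0$ be its divisor of poles on $X$. On $X_{F_i}$, the functions $1$ and $f$ generate a rank one subsheaf of $\pi_*\cO_X(M_0)$ whose pull-back is $\cO_X(M_0)$. Hence $\psi(M_0,1)\geq\deg M_0>0$.

It remains to prove \eqref{eq:jac}. We may suppose that $W=\Jac(s_0,\dots,s_n)\neq0$. Fix $\eps>0$, and take $q_0$ from \ref{prop:tower}(b). For $q=p^eq_0$, any $i$ and any section $s$, the model $E$ given there and \eqref{eq:lambda} yield
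\begin{equation}\label{eq:descend}
\lambda_{F_i^q}(s^{q_0})\geq\lambda_E(s^{q_0})-\eps q\geq q_0\lambda_{F_{i+e}}(s)-\eps q\geq q_0\chi(s)-\eps q.
\end{equation}

Choose $C$ such that $\chi(s_j^a)\geq a(\psi(s_j)-\eps)-C$ for all $j$ and all $a\geq0$. Let $s^\alpha$ be a monomial of degree $q-1$ in $s_0,\dots,s_n$. Write it as a $q_0$th power times a monomial whose exponents are less than $q_0$. The latter has $\lambda_{F_i^q}\geq0$, so \eqref{eq:descend} gives
\begin{equation}\label{eq:monomial}
\lambda_{F_i^q}(s^\alpha)\geq\sum_j\alpha_j\psi(s_j)-2\eps q-C',
\end{equation}
where $C'$ is independent of $i$, $q$ and $\alpha$.

There are $N=\binom{n+q-1}{n}$ such monomials, and $N$ is also the rank of the bundle $P^{q-1}$ of principal parts of order $q-1$ of $\cO_X((q-1)M)$. Put $b=N(q-1)/(n+1)=\binom{n+q-1}{n+1}$. The order filtration shows that
$$\det P^{q-1}=\cO_X\big(b(K_X+(n+1)M)\big).$$
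The exterior product of the jets of the $s^\alpha$ is $\pm W^b$. To see this, trivialise by $s_0^{q-1}$ and use the $s_j/s_0$ as \'etale coordinates at the generic point. The matrix of Hasse derivatives of the monomials is then unitriangular.

Taking jets of order $q-1$ is linear over $\cO_X^q$, and so over $\cO_{X_{F_i^q}}$. Suppose that we are given, on $X_{F_i^q}$, subsheaves $\cE_\alpha\subset\pi_*\cO_X((q-1)M)$ with $s^\alpha$ in the generic stalk of $\cE_\alpha$. The exterior product of jets is then a linear map $\bigotimes_\alpha\cE_\alpha\to\pi_*\det P^{q-1}$, and $W^b$ lies in the generic stalk of its image. Since $\sum_\alpha\alpha_j=b$ for each $j$, we obtain from \eqref{eq:monomial}
$$\lambda_{F_i}(W^b)\geq\lambda_{F_i^q}(W^b)\geq\sum_\alpha\lambda_{F_i^q}(s^\alpha)\geq b\sum_j\psi(s_j)-N(2\eps q+C').$$
This holds for all $i$, so
$$\psi(W)\geq\sum_j\psi(s_j)-(n+1)\frac{2\eps q+C'}{q-1}.$$
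Let $q\to\infty$, and then $\eps\to0$.
\end{proof}

\subsection{From gauges to valuations}

The next lemma is the usual smoothing of a power-multiplicative seminorm, cf.\ \cite[1.3.2]{BGR} and \cite[1.2.1]{Be}. We need to know that it preserves \eqref{eq:jac}.

\begin{lem}\label{lem:mult}
Let $\varphi$ be a gauge and $g$ a section with $\varphi(g)<\infty$. There is a gauge $v\geq\varphi$ such that $v(g)=\varphi(g)$ and $v(st)=v(s)+v(t)$ for all $s,t$.
\end{lem}

\begin{proof}
For a section $h$ with $\varphi(h)<\infty$, put
$$\varphi_h(s)=\lim_{m\to\infty}\big(\varphi(h^ms)-m\varphi(h)\big).$$
The sequence is non-decreasing, so $\varphi_h\geq\varphi$. Clearly $\varphi_h(0,1)=0$ and $\varphi_h(hs)=\varphi(h)+\varphi_h(s)$. The conditions \eqref{eq:gauge} pass to the limit. So does \eqref{eq:jac}, because
$$\Jac(h^ms_0,\dots,h^ms_n)=h^{m(n+1)}\Jac(s_0,\dots,s_n).$$
Thus $\varphi_h$ is a gauge.

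Consider the gauges $v\geq\varphi$ with $v(gs)=\varphi(g)+v(s)$ for all $s$. This set contains $\varphi_g$. It is closed under suprema of chains, and under $v\mapsto v_h$ whenever $v(h)<\infty$. By Zorn's lemma it has a maximal element $v$. If $v(h)<\infty$ then $v_h=v$, so $v(hs)=v(h)+v(s)$. If $v(h)=\infty$, the same equality follows from \eqref{eq:gauge}.
\end{proof}

\begin{lem}\label{lem:centre}
Let $Z$ be smooth, and let $v$ be a multiplicative gauge that is finite on some section of a very ample divisor $A$. There are a scheme point $\xi\in Z$, a function $w:\cO_{Z,\xi}\to[0,\infty]$ that is positive exactly on the maximal ideal, and a homomorphism $a:\Div(Z)\to\R$, with the following properties.
\begin{enumerate}
\item[(i)] If $f_M$ is a local equation of $M$ at $\xi$, then $v(M,s)=a(M)+w(sf_M)$.
\item[(ii)] The map $a$ vanishes on principal divisors and is non-negative on nef $\Q$-divisors.
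\item[(iii)] If $f_1,\dots,f_c$ is a regular system of parameters of $\cO_{Z,\xi}$, then $a(K_Z)\geq\sum_jw(f_j)$.
\end{enumerate}
\end{lem}

\begin{proof}
A gauge vanishes on units, in particular on $k^*$. So $v$ takes finitely many values on $H^0(Z,A)$, and we choose a section $h$ at which it is least. On the affine open set $U=\{h\neq0\}$ put $w(s/h^m)=v(s)-mv(h)$, for $s\in H^0(Z,mA)$. This is a valuation on $\cO(U)$, possibly taking the value $\infty$ on non-zero functions. It is non-negative, because $\cO(U)$ is generated by the $s/h$ with $s\in H^0(Z,A)$. Let $\xi$ be the prime ideal $\{w>0\}$, and extend $w$ to $\cO_{Z,\xi}$.

Call a section \emph{good} if it does not vanish at $\xi$. A good section of $mA$ has value $mv(h)$. Any good section can be multiplied into a good section of some $mA$. Hence good sections have finite values, and two good sections of the same divisor have the same value. This value is additive in the divisor. Every divisor is a difference of very ample ones, so the value extends to a homomorphism $a$ on $\Div(Z)$.

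Part (i) holds for $M=mA$ by definition, and follows for any $M$ on multiplying by a good section of some $mA-M$. The map $a$ is non-negative on base point free divisors. It therefore vanishes on principal divisors, and is non-negative on ample divisors. Passing to the limit gives (ii).

For (iii), as $k$ is perfect we can complete $f_1,\dots,f_c$ to $f_1,\dots,f_n\in\cO_{Z,\xi}$ such that $df_1\wedge\dots\wedge df_n$ generates the canonical sheaf at $\xi$. For large $m$ there is a good section $s_0$ of $mA$ such that each $s_j=s_0f_j$ is a section of $mA$. Their Jacobian is good, so \eqref{eq:jac} reads
$$a(K_Z)+(n+1)a(mA)\geq(n+1)a(mA)+\sum_{j=1}^nw(f_j).\qedhere$$
\end{proof}

We can now prove \ref{thm:cover}.

\begin{thm}\label{thm:model}
If $(X,\Delta)$ satisfies the hypotheses of \ref{thm:main}, there is a model $F\supset L$ with $\nu_1(F)<0$.
\end{thm}

\begin{proof}
By transport it is enough to find any model with $\nu_1<0$. Suppose that there is none. Then \eqref{eq:hyp} holds, and we have the gauge $\psi$ and the divisor $M_0$ of \ref{prop:jacobian}.

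Let $\rho:Z\to X$ be a log resolution, and write
$$K_Z+\sum_id_iD_i=\rho^*(K_X+\Delta).$$
The $D_i$ form a simple normal crossing divisor, all $d_i<1$, and $d_i<0$ only if $D_i$ is exceptional. Put $B=-(K_Z+\sum d_iD_i)$, which is nef and big. The rule $(M,s)\mapsto\psi(\rho_*M,s)$ defines a gauge on $Z$, which we still call $\psi$. We also write $M_0$ for the strict transform of $M_0$.

Let $A$ be an effective very ample divisor on $Z$, and let $\Sigma$ be the sum of the exceptional prime divisors. Apply \ref{lem:mult} to $\psi$ and $g=(M_0+A+\Sigma,1)$. Since $\rho_*\Sigma=0$, the resulting $v$ satisfies
$$v(M_0+A,1)+v(\Sigma,1)=\psi(g)=\psi(M_0+A,1)\leq v(M_0+A,1).$$
So $v(\Sigma,1)=0$, and hence $v(D_i,1)=0$ for every exceptional $D_i$. Also $v(A,1)<\infty$, and $v(M_0,1)\geq\psi(M_0,1)>0$.

Take $\xi,w,a$ from \ref{lem:centre}. Choose a regular system of parameters $f_1,\dots,f_c$ at $\xi$ that includes an equation of each $D_i$ through $\xi$. The $w(f_j)$ are positive, and are finite by \ref{lem:centre}(iii). For each $i$ we have $d_i\,v(D_i,1)\geq0$, that is, $d_i\,a(D_i)\geq-d_i\,w(f_{D_i})$. Therefore
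$$0\geq-a(B)=a(K_Z)+\sum_id_i\,a(D_i)\geq\sum_{j=1}^cw(f_j)-\sum_id_i\,w(f_{D_i}).$$
As all $d_i<1$, the right-hand side is positive unless $c=0$. So $\xi$ is the generic point of $Z$, and $a(B)=0$.

It follows that $w$ vanishes on $L^*$, so $a(M)=v(M,1)\geq0$ for every effective $M$. Since $B$ is big, some positive multiple $mB$ is linearly equivalent to the sum of $M_0$ and an effective divisor. Then $0=m\,a(B)\geq v(M_0,1)>0$, a contradiction.
\end{proof}

\section{Rational curves}

It remains to find the curves. This needs no assumption on the singularities or the canonical class.

\begin{prop}\label{prop:curves}
Let $F$ be a model with $\nu_1(F)<0$, and put $Y=X_F$. For every $m\geq1$ there are a variety $T$ and a morphism $T\times\PP^1\to Y$ such that the induced map $T\times(\PP^1)^m\to Y^m$ is dominant.
\end{prop}

\begin{proof}
Put $\delta=-\nu_1(F)>0$. Embed $Y$ by a very ample divisor $A$ of degree $\eta$, with homogeneous coordinates $x_l$. Let $e\geq2$ bound the degrees of a set of equations for $Y$. Let $D\geq m$ be a large integer, and put $J=eD$.

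We first describe the jets. Consider the $J$-jets $\zeta(z)$ of the punctured affine cone over the smooth locus of $Y$, up to scaling of the cone. They form a scheme affine over that smooth locus. Its sheaf of functions $\cJ=\bigoplus_N\cJ_N$ is graded by rescaling $z$. Given local \'etale coordinates $t_1,\dots,t_n$ on $Y$ and a local generator $x$ of $\cO(A)$, write
$$t_i(\zeta(z))=t_i(\zeta(0))+\sum_{j=1}^Jy_{ij}z^j,\qquad \frac{x(\zeta(z))}{x(\zeta(0))}=1+\sum_{j=1}^Jy_{n+1,j}z^j.$$
Locally $\cJ$ is the polynomial algebra in the $y_{ij}$, where $y_{ij}$ has weight $j$. Modulo polynomials in the variables of lower weight, the variables of weight $j$ transform like $dt_1,\dots,dt_n,dx/x$. These forms are a frame of the sheaf $\widehat\Omega$ of invariant $1$-forms on the cone, which is an extension
$$0\to\Omega_F\to\widehat\Omega\to\cO\to0.$$
The coefficient of $z^j$ in $x_l(\zeta(z))$ is a global map $u_{lj}:\cO(-A)\to\cJ_j$.

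Pull everything back to a model $K\supset F$ on which $\Omega_F$ has its strong filtration. Together with $\Omega_F\subset\widehat\Omega$, this filters $\widehat\Omega$ with strongly semistable quotients $\cQ_1,\cQ_2,\dots$. Make the same linear change in $y_{1j},\dots,y_{nj}$ for each $j$, so that the variables correspond to a frame adapted to the filtration. Attach slopes to the variables by
$$\sigma(y_{ij})=\nu_i(F)\quad(i\leq n),\qquad\sigma(y_{n+1,j})=0,\qquad\sigma(u_{lj})=-\eta,$$
and extend $\sigma$ additively to monomials.

The generic stalk of $\cJ$ is the polynomial ring $K[y]$. Using a rational trivialisation of $A$, regard the $u_{lj}$ as elements of it. Let $\mathfrak a\subset K[y]$ be the homogeneous ideal generated by the $u_{lj}$ with $j>D$.

\begin{claim}\label{claim:free}
There is a set $I_0$ of variables $y_{ij}$, with $i\leq n$, that is algebraically independent modulo $\mathfrak a$ and has the following property. If $m_j$ is the number of $i\leq n$ with $y_{ij}\notin I_0$, then
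$$\sum_{j=1}^J\frac{m_j}j\leq\frac{(n+1)e\eta}{\delta}.$$
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:free}]
Treat the $u_{lj}$ with $j>D$ as further variables, of weight $j$, and order the monomials $y^\alpha u^\beta$ as follows. Group the $y_{ij}$ into blocks indexed by pairs $(j,b)$, where $y_{ij}$ belongs to the quotient $\cQ_b$, and order the blocks lexicographically. The \emph{type} of $y^\alpha$ is the list $(\tau_{jb})$ of its degrees in the blocks. Compare types lexicographically, starting from the last block. Now declare a monomial with more factors $u$ to be smaller. Break ties by a lexicographic order on $\beta$, then by the type of $y^\alpha$, and finally by a lexicographic order on $\alpha$. This total order is compatible with multiplication.

Call a monomial of weight $N$ \emph{standard} if its image in $K[y]$ is not in the $K$-span of the images of smaller monomials of weight $N$. The standard monomials give a basis of $K[y]$, and a multiple of a non-standard monomial is non-standard.

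A change of coordinates or of adapted frame replaces each variable $y_{ij}$ by a linear combination of the variables in its block, plus a polynomial in earlier blocks. So types define a global filtration of $\cJ_N$, with quotients $\bigotimes_{j,b}\Sym^{\tau_{jb}}\cQ_b$. Consequently
\begin{equation}\label{eq:degJ}
\deg\cJ_N=\sum_{\wt(y^\alpha)=N}\sigma(y^\alpha).
\end{equation}
On the other hand, there is a surjection
$$\bigoplus_\beta\cO(-|\beta|A)\otimes\cJ_{N-\wt(u^\beta)}\to\cJ_N.$$
Filter its source by the pair consisting of $\beta$ and the type, in the order above, and give $\cJ_N$ the image filtration. Each quotient of the latter is a quotient of some $\cO(-|\beta|A)\otimes\bigotimes\Sym^{\tau_{jb}}\cQ_b$. So its $\mu^-$ is at least the common value of $\sigma$ on the corresponding monomials, and its rank is the number of these that are standard. Torsion only increases degrees, so
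\begin{equation}\label{eq:standard}
\deg\cJ_N\geq\sum_{M\text{ standard},\ \wt(M)=N}\sigma(M).
\end{equation}

The complement of a monomial ideal is a finite disjoint union of sets of the form $M_0\cdot\{\text{monomials in }I\}$, where $I$ is a set of variables. Choose such a decomposition of the standard monomials. Put $d=(n+1)J$, and for a set of variables $I$ put
$$P_I=\prod_{v\in I}\frac1{\wt(v)},\qquad h_I=\sum_{v\in I}\frac{\sigma(v)}{\wt(v)}.$$
Let $I_y$ be the set of all the $y_{ij}$, which has $d$ elements. As $t\to1^-$, the series $\sum t^{\wt(M)}$ and $\sum\sigma(M)t^{\wt(M)}$ over a piece of the decomposition are respectively
$$(P_I+o(1))(1-t)^{-|I|}\qquad\text{and}\qquad(P_Ih_I+o(1))(1-t)^{-|I|-1}.$$
Comparing Hilbert series shows that $|I|\leq d$ for every piece, and that $\sum_{|I|=d}P_I=P_{I_y}$, where the sum is over pieces. In the same way \eqref{eq:degJ} and \eqref{eq:standard} give $\sum_{|I|=d}P_Ih_I\leq P_{I_y}h_{I_y}$. So some piece has $|I|=d$ and $h_I\leq h_{I_y}$. For this piece,
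$$\sum_{y_{ij}\notin I}\frac{-\sigma(y_{ij})}j\leq\eta\sum_{u_{lj}\in I}\frac1j\leq\frac{\eta d}D=(n+1)e\eta.$$
Let $I_0$ consist of the $y_{ij}\in I$ with $i\leq n$. Since $-\sigma(y_{ij})\geq\delta$ for $i\leq n$, the required inequality follows.

All monomials in $I_0$ divide standard monomials, so they are standard. Suppose that a non-zero polynomial in $I_0$ lies in $\mathfrak a$; we may take it homogeneous. It is then a combination of images of monomials that contain some $u$. These are smaller than all monomials in the $y_{ij}$ alone, so the largest monomial of the polynomial is not standard, a contradiction.
\end{proof}

We return to the proposition. Since $K[I_0]\to K[y]/\mathfrak a$ is injective, there is a prime $\mathfrak p\supset\mathfrak a$ with $\mathfrak p\cap K[I_0]=0$. Let $K'$ be the fraction field of $K[y]/\mathfrak p$, which is finitely generated over $k$. Over $K'$ we have a jet $\zeta$ in the cone, based over the generic point of $Y$, whose coordinates $x_l(\zeta(z))$ are congruent modulo $z^{J+1}$ to polynomials of degree at most $D$. Substitute these polynomials into an equation of $Y$. The result has degree at most $eD=J$ and vanishes modulo $z^{J+1}$, so it is zero. The polynomials therefore define a morphism
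$$f:\PP^1_{K'}\to Y$$
whose $J$-jet at $0$ is the projection of $\zeta$. Put $g_i=t_i\circ f\in K'(z)$. Each $g_i$ is regular at $0$, and $g_i(0)\in K$.

Let $z_1,\dots,z_J$ be indeterminates, and put $K_z=K(z_1,\dots,z_J)$. Let $d_j$ be the transcendence degree over $K_z$ of the field generated by the $g_i(z_l)$, for $i\leq n$ and $l\leq j$. We claim that
\begin{equation}\label{eq:taylor}
nj-(m_1+\dots+m_j)\leq d_j.
\end{equation}
The divided differences $g_i[0,z_1,\dots,z_l]$, for $l\leq j$, lie in that field. Each is a power series in $z_1,\dots,z_l$ whose constant term is the $l$th Taylor coefficient of $g_i$ at $0$. Given an algebraic relation among some of them, with coefficients in $K[z_1,\dots,z_J]$, its part of lowest degree in the $z_l$ gives a non-trivial relation over $K$ among their constant terms. So the Taylor coefficients of orders $1,\dots,j$ have transcendence degree at most $d_j$ over $K$. The images of the variables of weight at most $j$ in $I_0$ are $K$-linear combinations of these coefficients, and they are algebraically independent. This proves \eqref{eq:taylor}.

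By symmetry in the $z_l$, the increments $d_j-d_{j-1}$ are non-increasing, and they are at most $n$. Suppose that $d_m<nm$. Then they are at most $n-1$ for $j\geq m$, so $d_j\leq(n-1)j+m$ for all $j$. By \eqref{eq:taylor}, $m_1+\dots+m_j\geq j-m$ for all $j\leq J$, and summation by parts gives
$$\sum_{j=1}^J\frac{m_j}j\geq\sum_{j=1}^J\frac1j-m.$$
The bound in \ref{claim:free} does not depend on $D$, so this is impossible once $D$ is large.

For such $D$ we have $d_m=nm$. Thus $(f(z_1),\dots,f(z_m))$ lies over the generic point of $Y^m$. Spreading $f$ out over a $k$-variety $T$ with function field $K'$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \ref{thm:model} there is a model $F\supset L$ with $\nu_1(F)<0$. Apply \ref{prop:curves} to $Y=X_F$, and compose with the finite surjective morphism $Y\to X$. A smooth Fano variety, with $\Delta=0$, is its own log resolution.
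\end{proof}

\begin{thebibliography}{KMM}

\bibitem[Be]{Be} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem[BM]{BM} F. Bogomolov, M. McQuillan, \emph{Rational curves on foliated varieties}, in Foliation theory in algebraic geometry, Springer, 2016.

\bibitem[BGR]{BGR} S. Bosch, U. G\"untzer, R. Remmert, \emph{Non-Archimedean analysis}, Grundlehren 261, Springer, 1984.

\bibitem[Bo]{Bo} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001).

\bibitem[Ca]{Ca} F. Campana, \emph{Connexit\'e rationnelle des vari\'et\'es de Fano}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

\bibitem[CZ]{CZ} Q. Chen, Y. Zhu, \emph{Very free curves on Fano complete intersections}, Algebr. Geom. 1 (2014).

\bibitem[CP]{CP} V. Cossart, O. Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I, II}, J. Algebra 320 (2008) and 321 (2009).

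\bibitem[De]{De} J.-P. Demailly, \emph{Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. 7 (2011).

\bibitem[Ek]{Ek} T. Ekedahl, \emph{Foliations and inseparable morphisms}, in Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. 46, Part 2, Amer. Math. Soc., 1987.

\bibitem[GNT]{GNT} Y. Gongyo, Y. Nakamura, H. Tanaka, \emph{Rational points on log Fano threefolds over a finite field}, J. Eur. Math. Soc. 21 (2019).

\bibitem[GX]{GX} B. Guo, S.-Y. Xie, \emph{Constructing rational curves via jets on projective varieties with non-nef canonical bundle}, with an appendix by B. Dong, G. Gao, Z. Sun and B. Wu, arXiv:2609.28465.

\bibitem[HM]{HM} C. Hacon, J. McKernan, \emph{On Shokurov's rational connectedness conjecture}, Duke Math. J. 138 (2007).

\bibitem[JLR]{JLR} E. Jovinelly, B. Lehmann, E. Riedl, \emph{Globally $F$-regular varieties are rationally chain connected}, arXiv:2611.25068.

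\bibitem[KMM]{KMM} J. Koll\'ar, Y. Miyaoka, S. Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992).

\bibitem[La1]{La1} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem[La2]{La2} A. Langer, \emph{On smooth projective D-affine varieties}, arXiv:1906.00227.

\bibitem[MR]{MR} V. B. Mehta, A. Ramanathan, \emph{Homogeneous bundles in characteristic $p$}, in Algebraic geometry: open problems, Lecture Notes in Math. 997, Springer, 1983.

\bibitem[RR]{RR} S. Ramanan, A. Ramanathan, \emph{Some remarks on the instability flag}, Tohoku Math. J. 36 (1984).

\bibitem[Sh]{Sh} M. Shen, \emph{Foliations and rational connectedness in positive characteristic}, J. Algebraic Geom. 19 (2010).

\bibitem[WW]{WW} J. Waldron, J. Witaszek, \emph{An irregular smooth Fano fourfold in positive characteristic}, arXiv:2609.29924.

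\bibitem[XZ]{XZ} C. Xu, Z. Zhuang, \emph{On positivity of the CM line bundle on K-moduli spaces}, Ann. of Math. 192 (2020).

\bibitem[Zh]{Zh} Q. Zhang, \emph{Rational connectedness of log $\mathbb Q$-Fano varieties}, J. Reine Angew. Math. 590 (2006).

\end{thebibliography}

\end{document}
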